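# The fluctuation exponent of a random walk among moving traps in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a random walk on $\mathbb Z^d$ conditioned, in the annealed sense, to survive until time $T$ in a Poisson system of independently moving traps. We prove that in three dimensions its displacement is of exact order $T^{1/4}$, for every finite killing rate and every trap density.

The proof adapts the duality between a path measure and a Poisson process of intervals, which Bazaes, Mukherjee, Sellke and Varadhan used for the Fröhlich polaron. It also shows that 1) in $d=1$ the fluctuation exponent is $1/3$, as conjectured by Athreya, Drewitz and Sun, 2) in $d=2$ the walk stays in a ball of polylogarithmic radius, and 3) the mean square displacement is of order $T$ if and only if $d\ge5$.

## 1. Introduction and main result

The *trapping problem* concerns a diffusing particle that is destroyed by contact with other diffusing particles. Let $X=(X_t)_{0\le t\le T}$ start at the origin of $\mathbb Z^d$ and jump to each neighbour at rate $\kappa>0$. Denote its law by $\mathbb P$. Each site initially carries an independent Poisson number of traps with mean $\nu>0$. The traps move independently and jump to each neighbour at rate $\rho>0$. Every trap at the position of $X$ kills it at rate $\gamma\in(0,\infty]$.

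After averaging over the traps, a given path survives with probability $e^{-\Psi(X)}$, where
$$\Psi(X)=\nu\sum_{y\in\mathbb Z^d}\mathbb E_y^Y\Big[1-\exp\Big(-\gamma\int_0^T\mathbf 1\{Y_t=X_t\}\,dt\Big)\Big]\tag{1.1}$$
and $Y$ is a trap started at $y$. The law of the walk conditioned on survival is the *annealed path measure*
$$\widehat{\mathbb P}_T(dX)=Z_T^{-1}e^{-\Psi(X)}\,\mathbb P(dX).\tag{1.2}$$
The basic question is how far the surviving particle travels. We write $|\cdot|$ for the supremum norm. Unless stated otherwise, constants may depend on $d,\kappa,\rho,\nu,\gamma$, but not on $T$. Our main result is the following.

**Theorem 1.1.** *Let $d=3$ and $\gamma<\infty$. There are $c>0$ and, for every $p\ge1$, $C_p<\infty$ such that for all $T\geq1$,*
$$\widehat{\mathbb E}_T|X_T|^2\ge c\,T^{1/2},\qquad \widehat{\mathbb E}_T\Big[\sup_{t\le T}|X_t|^p\Big]\le C_p\,T^{p/4}.$$

The same method covers the remaining dimensions.

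**Theorem 1.2.** *Let $\gamma\in(0,\infty]$. There is a numerical constant $C_0$ such that, with $\widehat{\mathbb P}_T$-probability tending to one,*
$$\sup_{t\le T}|X_t|\le T^{1/3}(\log T)^{C_0}\quad\text{if }d=1,\qquad \sup_{t\le T}|X_t|\le(\log T)^{C_0}\quad\text{if }d=2.$$

**Theorem 1.3.** *Let $\gamma<\infty$ and $T\ge2$. If $d\ge5$, then $cT\le\widehat{\mathbb E}_T|X_T|^2\le CT$. If $d=4$, then $\widehat{\mathbb E}_T|X_T|^2\ge cT/\log T$, and $\widehat{\mathbb E}_T|X_T|^2=o(T)$ as $T\to\infty$.*

Together with the lower bound of [1] recalled below, these results show that the fluctuation exponent equals $1/3$, $0$, $1/4$ in dimensions $1$, $2$, $3$, and $1/2$ in dimensions $d\ge4$.

### 1.1 Background: the annealed path measure

For immobile traps the surviving path is confined to a ball of radius of order $T^{1/(d+2)}$, see [20]. Moving traps arise in the reaction kinetics studied by Bramson and Lebowitz [7]. Drewitz, Gärtner, Ramírez and Sun [9] showed that $-\log Z_T$ is of order $\sqrt T$, $T/\log T$ and $T$ for $d=1$, $d=2$ and $d\ge3$, respectively. The behaviour of the path is among the open problems in the survey [2]. The earlier results known to us are these.

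1. For $d=1$ and $\gamma\in(0,\infty]$, Athreya, Drewitz and Sun [1] proved that there is $c>0$ such that, for every $\varepsilon>0$,
$$\widehat{\mathbb P}_T\Big[cT^{1/3}\le\sup_{t\le T}|X_t|\le T^{11/24+\varepsilon}\Big]\to1 .$$
They conjectured that $1/3$ is the correct exponent. For the Brownian analogue, Öz [16] obtained the upper exponent $5/11$.
2. For $d\ge6$ and small $\gamma$, the same three authors [3] proved an invariance principle.

To our knowledge, the exponent was not known in any dimension $d\le5$, nor for large $\gamma$ in any dimension.

A heuristic links the problem to the polaron. A trap that meets the walk twice is counted only once in (1.1). With $p_t$ the transition kernel of a trap, $-\Psi$ therefore contains the attractive term $\nu\gamma^2\iint_{s<t} p_{t-s}(X_t-X_s)\,ds\,dt$. This term charges a displacement $x\ll\sqrt L$ over a time $L$ about $x^2L^{1-d/2}$, which suggests $x\approx L^{1/4}$ in $d=3$.

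The remaining terms of $\Psi$ are many-body terms with alternating signs. So neither the Gaussian mixture representation of [14, 4] nor the Gaussian correlation method of [19, 5] applies directly.

### 1.2 An outline of the proof and constituent results

We take the following strategy from Bazaes, Mukherjee, Sellke and Varadhan [4], whose work builds on [14]. Couple the path to a point process of time intervals that is Poisson given the path. Deduce monotonicity, and with it subadditivity of the variance. Then bound the displacement by finding enough intervals to tie distant times together. In [4] an interval is a spring between two points of a Gaussian path. Here it forces two points of the path to lie on the same side of a hyperplane.

*Step 1 (Duality).* We fold the walk and the traps along a hyperplane. A folded trap that meets the folded walk at times $s$ and $t$, without visiting the hyperplane in between, produces the interval $[s,t]$. Given the intervals, the signs of the excursions of the walk are independent coins on clusters. This is a coupling of Edwards–Sokal type [10]. Reflection clusters go back to Wolff [21] and were used for random surfaces in [8]. That folding decreases $\Psi$ is close to the Pascal principle [13, 9] and to the rearrangement inequality of [17].

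*Step 2 (Diffusive bound).* By Step 1, consecutive increments tend to point in opposite directions. This gives diffusive upper bounds on all moments, in every dimension and on every time window.

*Step 3 (Intervals between two blocks).* In $d\ge3$, two blocks of length of order $L$, at distance $x\le\sqrt L$ from the hyperplane, are joined by intervals of total intensity at least $cx^2L^{1-d/2}$. A recursion over scales then gives $L^{1/4}$ in $d=3$. A compactness argument gives subdiffusivity in $d=4$.

*Step 4 (Lower bounds).* These follow from a Cramér–Rao inequality for the jumps of the walk.

*Step 5 (Recurrent dimensions).* If the path has diameter at most $A$, we construct intervals from traps that stay away from it outside one or two windows of length about $A^2$. Merging windows hierarchically, in the spirit of [15], we improve $A$ to $A/2$ and iterate.

We do not identify scaling limits or the logarithmic corrections in $d=1,2,4$, and we do not treat $\gamma=\infty$ when $d\geq3$.

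**Organization of the article.** Steps 1–5 occupy Sections 2–6, in that order. Appendix A contains random walk estimates. We write $\operatorname{osc}(I)=\sup_{s,t\in I}|X_t-X_s|$, drop the index $T\geq1$ from $\widehat{\mathbb P}_T$, and use $\|\cdot\|_p$ for the norm of a random variable in $L^p(\widehat{\mathbb P})$.

## 2. Duality between the path measure and a point process of intervals

### 2.1 Folding

We regard a trap as a two-sided path $Y$ together with a Poisson clock of rate $\gamma$. For $\gamma=\infty$ the clock rings at all times. Let $\mathbf M$ be the intensity measure of the traps. Under $\mathbf M$, the position at any fixed time is distributed as $\nu$ times counting measure, and from there $Y$ runs as independent random walks forwards and backwards.

A trap *kills* at time $t$ if its clock rings at $t$ and $Y_t=X_t$. For a finite union of intervals $B\subset[0,T]$, let $\Psi_B(X)$ be the $\mathbf M$-mass of traps that kill at some time in $B$. Thus $\Psi=\Psi_{[0,T]}$. Each $\Psi_B$ is invariant under translations and reflections of $X$.

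Call $\{x^1=0\}$ the *mirror*, and put $\bar x=(|x^1|,x^2,\dots,x^d)$. The *excursions* of $X$ are the connected components of $\{t\in B:X^1_t\neq0\}$. There are finitely many, and each has a sign $\sigma_t=\operatorname{sign}X^1_t$. Fix the folded path $\bar X$.

**Definition 2.1.** Let $\zeta$ be a folded trap $\bar Y$ with its clock.

1. A *contact* of $\zeta$ is a ring time $t\in B$ with $\bar Y_t=\bar X_t$.
2. An *interval* of $\zeta$ is a time interval $[s,t]$ whose endpoints are contacts and on which $\bar Y^1>0$.
3. We write $\sigma\sim\zeta$ if $\sigma_s=\sigma_t$ for all intervals $[s,t]$ of $\zeta$.
4. Let $k(\zeta)$ be the number of excursions of $\bar Y$ that contain contacts. Let $\Pi$ be the image of $\mathbf M$ under folding, restricted to those $\zeta$ with at least one contact and no contact on the mirror, and weighted by $2^{-k(\zeta)}$.

The measure $\Pi$ depends only on $\bar X$, and its mass is at most $2\Psi_B(\bar X)<\infty$.

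**Theorem 2.2.** *Let $\xi$ be a Poisson process with intensity $\Pi$. Then*
$$e^{-\Psi_B(X)}=e^{-\Psi_B(\bar X)}\,w(\sigma),\qquad w(\sigma):=e^{-\Pi(\zeta:\,\sigma\not\sim\zeta)}=\mathbf P\big[\sigma\sim\zeta\text{ for all }\zeta\in\xi\big].\tag{2.1}$$

*Proof.* Under $\mathbf M$, given $\zeta$, the signs of the excursions of $Y$ are independent and uniform. A trap without contacts never kills, and a contact on the mirror always kills. In the remaining case, the trap avoids killing exactly when, in each of the $k(\zeta)$ excursions, its sign is opposite to $\sigma_t$ at every contact $t$. This has conditional probability $2^{-k(\zeta)}\mathbf 1\{\sigma\sim\zeta\}$. Hence
$$\Psi_B(X)=\mathbf M(\text{there is a contact})-\Pi(\zeta:\sigma\sim\zeta).$$
Subtract the same identity for $\bar X$, whose signs are all $+$. The last equality in (2.1) is the Poisson void probability. ∎

Now take $B=[0,T]$, a time $r$ and an integer $m$. To *place the mirror at level $m$ from $X_r$* means to translate the path so that $X_r=-me_1$. Any other coordinate may play the role of the first.

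Under $\mathbb P$, given $\bar X$, the signs are uniform, except that $\sigma_r$ is prescribed when $m\ne0$. Also $w(-\sigma)=w(\sigma)$. So under $\widehat{\mathbb P}(\,\cdot\mid\bar X)$ the law of $\sigma$, up to a global sign, is proportional to $w$.

Formula (2.1) thus couples $X$ with a point process. Given $X$, that process is Poisson with intensity $\mathbf 1\{\sigma\sim\zeta\}\Pi(d\zeta)$. Given the process and $\bar X$, the signs are, up to a global sign, independent coins on the *clusters* of excursions joined by intervals.

### 2.2 A correlation inequality

Let $S$ be a set of excursions, chosen as a function of $\bar X$. For $\mathsf s\in\{\pm\}^S$ put
$$\mathcal G_S(\mathsf s)=\Pi\big(\zeta:\ \text{all contacts of $\zeta$ lie in excursions of }S,\ \ \mathsf s\not\sim\zeta\big).$$

**Corollary 2.3.** *For every $B$,*
$$\sum_{\sigma:\ \sigma|_S=\mathsf s}w(\sigma)\le e^{-\mathcal G_S(\mathsf s)}\sum_{\sigma:\ \sigma|_S\equiv+}w(\sigma).\tag{2.2}$$
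*Consequently, for $B=[0,T]$ and any placement of the mirror,*
$$\widehat{\mathbb P}\big[\sigma|_S=\pm\mathsf s\mid\bar X\big]\le e^{-\mathcal G_S(\mathsf s)}\,\widehat{\mathbb P}\big[\sigma\text{ is constant on }S\mid\bar X\big].\tag{2.3}$$

*Proof.* Let $\xi'$ consist of the points of $\xi$ that have a contact outside $S$. Then
$$w(\sigma)=e^{-\mathcal G_S(\sigma|_S)}\,\mathbf P[\sigma\sim\zeta\text{ for all }\zeta\in\xi'].$$
Fix $\xi'$, and let $j$ be the number of its clusters that do not meet $S$. The number of compatible $\sigma$ with $\sigma|_S=\mathsf s$ is either $0$ or $2^j$. For $\mathsf s\equiv+$ it is $2^j$. Average over $\xi'$ and use $\mathcal G_S(+)=0$. ∎

In particular, with the convention $\sigma_t=0$ on the mirror,
$$\widehat{\mathbb E}[\sigma_s\sigma_t\mid\bar X]\ge0\qquad\text{for all }s,t.\tag{2.4}$$

## 3. A diffusive bound in every dimension

This section establishes the following estimate for all $d\ge1$ and $\gamma\in(0,\infty]$.

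**Proposition 3.1.** *For every $p\ge4$ and every interval $I\subset[0,T]$ with $|I|\ge1$,*
$$\|\operatorname{osc}(I)\|_p\le Cp^{3/2}\sqrt{|I|}.$$

We begin with windows of length one.

**Lemma 3.2.** *If $I=[s,t]\subset[0,T]$ has length one and the event $F$ depends only on the increments of $X$ in $I$, then $\widehat{\mathbb P}[F]\le C\,\mathbb P[F]$.*

*Proof.* Let $B=[0,s]\cup[t,T]$, so that $\Psi_B\le\Psi\le\Psi_B+\Psi_I$. A trap first meets the walk in $I$ either at time $s$, or at a jump of the walk, or by jumping onto it. Hence $\Psi_I\le\nu(1+2d\rho+N_I)$, where $N_I$ counts the jumps of $X$ in $I$.

The quantity $\Psi_B$ depends on the increments in $I$ only through $X_t-X_s$. Put
$$\varphi(z)=\mathbb E[e^{-\Psi_B}\mid X_t-X_s=z].$$
Let $z'$ be obtained from $z$ by replacing $z^1$ by the element $\epsilon\in\{0,1\}$ of the same parity. We claim that $\varphi(z)\le\varphi(z')$.

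If $|z^1|=\epsilon$, this holds by symmetry. Otherwise place the mirror at level $(z^1+\epsilon)/2$ from $X_s$. The two pieces of the path are independent walks issued from $X_s$ and $X_t$, and their folded law is the same for $z$ and $z'$. The signs $\sigma_s,\sigma_t$ differ for $z$ and agree for $z'$. The claim follows from (2.1) and (2.2), with $S$ consisting of the excursions that contain $s$ and $t$.

Repeating this in each coordinate gives $\varphi\le\varphi^*:=\max_{z\in\{0,1\}^d}\varphi(z)$. Therefore $Z_T\widehat{\mathbb P}[F]\le\varphi^*\mathbb P[F]$. On the other hand,
$$Z_T\ge\mathbb E\big[e^{-\Psi_I}\varphi(X_t-X_s)\big]\ge c\varphi^*.\qquad∎$$

*Proof of Proposition 3.1.* Let $r<s<t$, $a=X_s^1-X_r^1$ and $b=X_t^1-X_s^1$. Place the mirror at level $0$ from $X_s$. Then $\bar X$ determines $|a|$ and $|b|$, and by (2.4) the event $ab<0$ is conditionally at least as likely as $ab>0$. With Bonami's two-point inequality [6] we get, for $p\ge2$,
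$$\widehat{\mathbb E}|a+b|^p\le\widehat{\mathbb E}\,\frac{|a+b|^p+|a-b|^p}2\le\widehat{\mathbb E}\big(a^2+(p-1)b^2\big)^{p/2}.$$
Hence
$$\|a+b\|_p^2\le\|a\|_p^2+(p-1)\|b\|_p^2.\tag{3.1}$$
Inequalities of this form for dependent sums appear in [18].

By Lemma 3.2, $\|N_J\|_p\le Cp$ whenever $|J|\le1$. Iterating (3.1) with steps of length at most one yields $\|X_t-X_s\|_p\le Cp^{3/2}\sqrt{t-s}$ for $t-s\ge1/2$.

Now halve $I$ repeatedly until the pieces have length in $(1/2,1]$. The largest of the $2^j$ increments of generation $j$ has norm at most $Cp^{3/2}2^{j/p-j/2}\sqrt{|I|}$. The same bound holds for the largest oscillation over a final piece. Since $p\ge4$, summing over $j$ completes the proof. ∎

## 4. Estimating the displacement for $d\geq3$

Throughout this section $\gamma<\infty$. We prove the upper bound in Theorem 1.1 and subdiffusivity in $d=4$.

### 4.1 Intervals between two blocks

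**Lemma 4.1.** *Let $d\ge3$, $L\ge R\ge1$ and $x\ge1$. Let $I,J\subset[0,T]$ be intervals of length $b$. Suppose that for all $s\in I$ and $t\in J$,*
$$L/R\le t-s\le L,\qquad x\le\bar X^1_s,\ \bar X^1_t\le R\sqrt L,\qquad|\bar X_t-\bar X_s|\le R\sqrt L.$$
*Then $I$ and $J$ have constant signs $\sigma_I,\sigma_J$, and*
$$\widehat{\mathbb P}[\sigma_I\ne\sigma_J\mid\bar X]\le\exp\big(-c_R\,b^2x^2L^{-1-d/2}\big)\,\widehat{\mathbb P}[\sigma_I=\sigma_J\mid\bar X].$$

*Proof.* By (2.3), it suffices to bound from below the $\Pi$-mass of those $\zeta$ that have exactly two contacts, $s\in I$ and $t\in J$, with $[s,t]$ an interval of $\zeta$. The trap can be on either side of the mirror during $[s,t]$, which cancels the weight $1/2$. By the Mecke formula [11] for the clock, this mass equals
$$\nu\gamma^2\int_I\int_Jp^+_{t-s}(\bar X_s,\bar X_t)\,\mathbb E_{s,t}\big[e^{-\gamma\mathcal L}\big]\,dt\,ds,\qquad\mathcal L=\int_0^T\mathbf 1\{\bar Y_r=\bar X_r\}\,dr.\tag{4.1}$$
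Here $p^+$ is the kernel of a trap killed at the mirror. Under $\mathbb E_{s,t}$, the trap is a bridge from $u=\bar X_s$ to $v=\bar X_t$ that avoids the mirror during $[s,t]$, continued by free walks in both time directions.

The two free parts contribute at most $4\int_0^\infty p_r(0)\,dr<\infty$ to $\mathbb E_{s,t}\mathcal L$. For the bridge, let $\tau=t-s$ and $1\le r\le\tau/2$. By Lemma A.1, the probability that it is at a given site $y$ at time $s+r$ is
$$\frac{p_r^+(u,y)\,p^+_{\tau-r}(y,v)}{p^+_\tau(u,v)}\le C_R\,\frac{y^1}{u^1}\,p_r^+(u,y)\le C_R\,r^{-d/2}.$$
The second half of the bridge is symmetric. Thus $\mathbb E_{s,t}\mathcal L\le C_R$ whatever the path $\bar X$, and Jensen's inequality gives $\mathbb E_{s,t}[e^{-\gamma\mathcal L}]\ge c_R$. Finally, (A.2) gives $p^+_{t-s}(u,v)\ge c_Rx^2L^{-1-d/2}$ in (4.1). ∎

### 4.2 The upper bound in three dimensions

Let $d=3$ and let $W\subset[0,T]$ be an interval of length $L\geq n\ge12$. Divide it into $n$ equal blocks $I_1,\dots,I_n$ with left endpoints $t_1,\dots,t_n$. Call $j<k$ *distant* if $k-j\ge n/3$, and put
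$$M=\max_j\operatorname{osc}(I_j),\qquad D=\max_{j<k\text{ distant}}|X_{t_k}-X_{t_j}|.$$
Every index is distant from $1$ or from $n$, and these two are distant from each other. Therefore
$$\operatorname{osc}(W)\le2M+3D.\tag{4.2}$$

For distant $j<k$ and $8\le x\le\sqrt L$ we have
$$\widehat{\mathbb P}\Big[\operatorname{osc}(I_j),\operatorname{osc}(I_k)\le\tfrac x4,\ \ x\le|X_{t_k}-X_{t_j}|\le\sqrt L\Big]\le6\exp\Big(-\frac{cx^2}{n^2\sqrt L}\Big),\tag{4.3}$$
with $c$ independent of $n$. To see this, use symmetry to assume $X^1_{t_k}-X^1_{t_j}\ge x$, at the price of the factor $6$. Place the mirror at level $\lceil x/2\rceil$ from $X_{t_j}$. The two blocks then lie on opposite sides, at distance at least $x/8$ from the mirror. Apply Lemma 4.1 with $R=4$ and $b=L/n$.

We first exclude oscillations of diffusive size.

**Lemma 4.2.** *For every $q<\infty$, $\ \widehat{\mathbb P}[\operatorname{osc}(W)>\sqrt L]\le C_qL^{-q}$.*

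*Proof.* We may assume that $L$ is large. Take $n=\lceil L^{1/10}\rceil$ and $a=\sqrt L/16$. By Proposition 3.1, the events $M>a$ and $\operatorname{osc}(W)>L$ have probability $O(L^{-q})$ for every $q$.

Outside these events, (4.2) shows that $\operatorname{osc}(W)>\sqrt L$ forces one of the events
$$\mathcal E_{jk}(z)=\{\operatorname{osc}(I_j),\operatorname{osc}(I_k)\le a,\ X_{t_k}-X_{t_j}=z\},$$
with $j<k$ distant and $\sqrt L/4<|z|\le L$.

Suppose $|z^1|>\sqrt L$. Form $z'$ by replacing $z^1$ by an integer $\tilde z$ of the same sign and parity with $\sqrt L/4\le|\tilde z|\le\sqrt L/2$. Place the mirror at level $(z^1+\tilde z)/2$ from $X_{t_j}$. On $\mathcal E_{jk}(z)$ and $\mathcal E_{jk}(z')$, both $X_{t_j}$ and $X_{t_k}$ are farther than $a$ from the mirror. So these two events are one and the same event for $\bar X$, intersected with $\{\sigma_{I_j}\ne\sigma_{I_k}\}$ and $\{\sigma_{I_j}=\sigma_{I_k}\}$, respectively. By (2.3),
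$$\widehat{\mathbb P}[\mathcal E_{jk}(z)]\le\widehat{\mathbb P}[\mathcal E_{jk}(z')].$$

Doing this in each coordinate reduces the problem to $\sqrt L/4\le|z|\le\sqrt L$. There, (4.3) with $x=\sqrt L/4$ gives the bound $6\exp(-cL^{3/10})$. The number of triples $(j,k,z)$ is polynomial in $L$. ∎

**Proposition 4.3.** *For $d=3$, $p\geq1$ and $L\ge1$, $\ \|\operatorname{osc}(W)\|_p\le C_pL^{1/4}$.*

*Proof.* We may assume $p\ge8$. Let $a_p(L)$ be the supremum of $\|\operatorname{osc}(W)\|_p$ over all $T$ and all intervals $W\subset[0,T]$ of length $L$. Fix $n=28^8$, let $L\geq n$, and put $F=\{\operatorname{osc}(W)\le\sqrt L\}$.

Lemma 4.2, Proposition 3.1 and the Cauchy–Schwarz inequality give $\|\operatorname{osc}(W)\mathbf 1_{F^c}\|_p\le C_p$. By (4.3), for $x\ge8$,
$$\widehat{\mathbb P}[D\ge x,\ F]\le\widehat{\mathbb P}[4M>x]+6n^2\exp\big(-cx^2/(n^2\sqrt L)\big).$$
Integrating against $px^{p-1}dx$ yields $\|D\mathbf 1_F\|_p\le4\|M\|_p+C_pL^{1/4}$.

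Since $\|M\|_p\le n^{1/p}a_p(L/n)$, inequality (4.2) now gives
$$a_p(L)\le14\,n^{1/8}a_p(L/n)+C_pL^{1/4}=\tfrac12n^{1/4}a_p(L/n)+C_pL^{1/4}.$$
The function $a_p$ is bounded on $[1,n]$ by Proposition 3.1. By induction, $a_p(L)/L^{1/4}$ is bounded on $[1,\infty)$. ∎

### 4.3 Subdiffusivity in four dimensions

**Proposition 4.4.** *If $d=4$, then $\widehat{\mathbb E}_T|X_T|^2=o(T)$.*

*Proof.* For $r<s<t$, place the mirror at level $0$ from $X_s$. Then
$$\|X^1_t-X^1_r\|_2^2=\|X^1_s-X^1_r\|_2^2+\|X^1_t-X^1_s\|_2^2-2\,\widehat{\mathbb E}\big[\bar X^1_r\bar X^1_t\,\sigma_r\sigma_t\big].\tag{4.4}$$
The last expectation is nonnegative by (2.4). Let $V(L)$ be the supremum of $\|X^1_{r+L}-X^1_r\|_2^2$ over all $T$ and $r$. This function is locally bounded and subadditive, so $V(L)/L$ has a limit $v$. By symmetry of the coordinates, it suffices to show that $v=0$.

Suppose $v>0$. For each $L$, choose $T$ and $r$ with $\|X^1_{r+L}-X^1_r\|_2^2=(v+o(1))L$. Fix $u\in(0,1)$ and put $s=r+uL$, $t=r+L$. Then (4.4) implies
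$$\widehat{\mathbb E}\big[\bar X^1_r\bar X^1_t\,\sigma_r\sigma_t\big]=o(L).\tag{4.5}$$

By Proposition 3.1, along a subsequence the processes $L^{-1/2}(X_{r+\theta L}-X_r)$, $0\le\theta\le1$, converge in law to a continuous process $U$ with $\mathbb E(U^1_1)^2=v$. Thus $U_1^1\ne U_0^1$ with positive probability. By continuity, there are a rational $u\in(0,1)$ and $\varepsilon\in(0,1/3)$ such that the open event
$$\sup_\theta|U_\theta|<1/\varepsilon,\qquad|U^1_\theta-U^1_u|>\varepsilon\ \text{ for all }\theta\in[0,\varepsilon]\cup[1-\varepsilon,1]$$
has positive probability.

Take this $u$, and let $I=[r,r+\varepsilon L]$ and $J=[t-\varepsilon L,t]$. With probability bounded away from zero, $\bar X$ satisfies the hypotheses of Lemma 4.1 with $x=\varepsilon\sqrt L$, $b=\varepsilon L$ and $R=4/\varepsilon$. In $d=4$ we have $b^2x^2L^{-3}=\varepsilon^4$. So on this event $\widehat{\mathbb E}[\sigma_r\sigma_t\mid\bar X]\ge c_\varepsilon>0$. On its complement we have (2.4). The left side of (4.5) is therefore at least $c'_\varepsilon L$ along the subsequence, a contradiction. ∎

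## 5. Lower bounds: proofs of Theorems 1.1 and 1.3

Let $d\ge3$ and $\gamma<\infty$. We prove the following bound.

**Proposition 5.1.** *With $\displaystyle\mathsf m(T)=\int_0^T(1+\tau)^{1-d/2}\,d\tau$, we have $\widehat{\mathbb E}_T|X_T|^2\ge cT/\mathsf m(T)$ for all $T\ge1$.*

Identify $X$ with its set of jumps $u=(t,e)$, where $t\in[0,T]$ and $e$ is a unit vector. Write $X+u$ for the path with the jump $u$ inserted, and $\nabla_uF=F(X+u)-F(X)$.

**Lemma 5.2.** *For every path $X$ and all $u=(s,e)$, $v=(t,e')$,*
$$|\nabla_u\nabla_v\Psi|\le C(1+|t-s|)^{1-d/2}.$$

*Proof.* Let $\tau=t-s\ge0$. By translation invariance we may keep the path fixed on $[s,t]$. Inserting $u$ then shifts the past by $-e$, and inserting $v$ shifts the future by $e'$.

Let $f(y)$ be the probability that a trap located at $y$ at time $s$ kills before $s$. Let $g(y)$ be the probability that a trap located at $y$ at time $t$ kills after $t$. Let $P(y,y')\le p_\tau(y-y')$ be the probability that a trap moves from $y$ to $y'$ during $[s,t]$ without killing. Then
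$$\Psi=\Psi_{[s,t]}+\nu\sum_{y,y'}P(y,y')\big(f(y)+g(y')-f(y)g(y')\big).$$
Only the product $fg$ survives both differences. Writing $\nabla$ for a nearest-neighbour difference in space, we obtain
$$|\nabla_u\nabla_v\Psi|\le\nu\sum_{y,y'}p_\tau(y-y')\,|\nabla f(y)|\,|\nabla g(y')|.$$

Decomposing according to the last killing time gives
$$g(y)=\gamma\int_t^Tp_{r-t}(X_r-y)\,q(r)\,dr,$$
where $q(r)\in[0,1]$ does not depend on $y$. The same holds for $f$ with time reversed. Hence
$$|\nabla_u\nabla_v\Psi|\le\nu\gamma^2\int_0^\infty\!\!\int_0^\infty\big\||\nabla p_r|*p_\tau*|\nabla p_{r'}|\big\|_{\ell^\infty}\,dr\,dr'.$$
Put the $\ell^\infty$ norm on the factor with the largest time, and the $\ell^1$ norm on the other two. By (A.0), the integrand is at most $C(rr')^{-1/2}(1+\tau+r+r')^{-d/2}$. Its integral is $C'(1+\tau)^{1-d/2}$. ∎

*Proof of Proposition 5.1.* Put $\lambda_u(X)=\kappa e^{-\nabla_u\Psi(X)}$. Under $\mathbb P$ the jumps form a Poisson process. The Mecke formula therefore gives the Georgii–Nguyen–Zessin identity
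$$\widehat{\mathbb E}\sum_{u\in X}F(u,X)=\widehat{\mathbb E}\int\lambda_u(X)F(u,X+u)\,du,\tag{5.1}$$
where $du$ is Lebesgue measure times counting measure. All terms below are integrable, because $0\le\Psi\le\nu\gamma T$.

Let $h(t,e)=e^1$, so that $X_T^1=\sum_{u\in X}h(u)$. Define
$$\Xi=X^1_T-\int h(u)\lambda_u\,du.$$
By (5.1),
$$\widehat{\mathbb E}[F\,\Xi]=\widehat{\mathbb E}\int h(u)\lambda_u\nabla_uF\,du.\tag{5.2}$$

With $F=X_T^1$ this gives $\widehat{\mathbb E}[X^1_T\Xi]=\mathcal N:=\widehat{\mathbb E}\int h(u)^2\lambda_u\,du$. By (5.1), $\mathcal N$ is the mean number of jumps in the first coordinate, so $\mathcal N\le CT$ by Lemma 3.2. For $u=(t,e_1)$ and $v=(t,-e_1)$ we have $X+u+v=X$. Thus $\lambda_u\lambda_v=\kappa^2e^{\nabla_u\nabla_v\Psi}\ge c$ by Lemma 5.2, and $\mathcal N\ge cT$.

Next take $F=\Xi$ in (5.2), and use $\lambda_v(X)=\lambda_v(X+u)e^{\nabla_u\nabla_v\Psi}$. Lemma 5.2 and two applications of (5.1) give
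$$\begin{aligned}\widehat{\mathbb E}\,\Xi^2&\le\mathcal N+\widehat{\mathbb E}\iint\lambda_u(X)\lambda_v(X+u)\,\big|e^{\nabla_u\nabla_v\Psi}-1\big|\,du\,dv\\&\le\mathcal N+C\,\widehat{\mathbb E}\sum_{(s,e)\ne(t,e')\in X}(1+|t-s|)^{1-d/2}\ \le\ CT\,\mathsf m(T).\end{aligned}$$
In the last step we grouped the jumps into unit intervals and used $\widehat{\mathbb E}N_I^2\le C$. The Cauchy–Schwarz inequality now yields
$$\widehat{\mathbb E}(X_T^1)^2\ge\mathcal N^2/\widehat{\mathbb E}\,\Xi^2\ge cT/\mathsf m(T).\qquad∎$$

*Proof of Theorems 1.1 and 1.3.* The function $\mathsf m(T)$ is of order $\sqrt T$, $\log T$ and $1$ for $d=3$, $d=4$ and $d\ge5$, respectively. This gives the lower bounds. The upper bounds are Propositions 4.3, 4.4 and 3.1. ∎

## 6. Confinement in dimensions one and two: proof of Theorem 1.2

Let $d\in\{1,2\}$, $\gamma\in(0,\infty]$ and $\Lambda=\log T$. Fix $K\ge1$. In this section $c$ and $C$ may depend on $K$, and $T$ is large depending on $K$ and the model. All exponents of $\Lambda$ are numerical constants.

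Let $\mathcal R$ be the event that
$$\operatorname{osc}(I)\le\Lambda^2\sqrt{|I|}\qquad\text{for all intervals }I\subset[0,T]\text{ with }|I|\ge1.$$
Apply Proposition 3.1 with $p=\Lambda$, and take a union bound over the intervals with endpoints in $\mathbb Z\cup\{T\}$. This shows that $\widehat{\mathbb P}[\mathcal R]\to1$.

Put $A_0=T^{1/3}\Lambda^{C_1}$ if $d=1$, and $A_0=\Lambda^{C_1}$ if $d=2$. Here $C_1\geq20$ is a numerical constant chosen below.

**Proposition 6.1.** *For $A_0\le A\le K\sqrt T$,*
$$\widehat{\mathbb P}\big[\mathcal R,\ A/2<\operatorname{osc}([0,T])\le A\big]\le1/T.$$

*Proof of Theorem 1.2.* Sum this bound over the $O(\Lambda)$ values $A=2^{-j}K\sqrt T\ge A_0$. With Proposition 3.1,
$$\limsup_{T\to\infty}\widehat{\mathbb P}[\operatorname{osc}([0,T])>2A_0]\le\limsup_{T\to\infty}\widehat{\mathbb P}[\operatorname{osc}([0,T])>K\sqrt T]\le C'K^{-4},$$
where $C'$ does not depend on $K$. Let $K\to\infty$ and take $C_0=C_1+1$. ∎

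It remains to prove Proposition 6.1. Fix $A$, and let $\mathcal O=\mathcal R\cap\{\operatorname{osc}([0,T])\le A\}$. Divide $[0,T]$ into *windows* $W_1,\dots,W_n$ of a common length $\ell\in[A^2/K^2,2A^2/K^2]$. Set
$$\delta=\lceil A\Lambda^{-2}\rceil,\qquad\eta=\lceil A\Lambda^{-5}\rceil,\qquad\varepsilon=\Lambda^{-7},\qquad R=6K^2.$$
We use mirrors at levels $|m|\le A$ from $X_0$, in each coordinate. On $\mathcal O$ the folded path stays in $Q=[-2A,2A]^d$. Let
$$\mathcal B=\{y\in\mathbb Z^d:4A\le y^1\le5A,\ |y^2|\le A\},$$
where the last condition is omitted if $d=1$.

### 6.1 Constructing intervals

A trap started in $\mathcal B$ avoids $Q$ for a time $T$ with probability at least $\phi$, where
$$\phi=A/(\Lambda\sqrt T)\quad(d=1),\qquad\phi=\Lambda^{-2}\quad(d=2).\tag{6.1}$$
For $d=1$ this follows from the reflection principle. For $d=2$, the trap reaches distance $T^2$ before entering $Q$ with probability at least $c/\Lambda$, see [12, Section 6.4]. From there it is unlikely to return within time $T$. While a trap avoids $Q$ it has no contacts.

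**Lemma 6.2.** *Let $[t_0,t_1]$ have length at most $RA^2$. Let it contain $k\in\{1,2\}$ intervals $I_j\subset[0,T]$, each of length at least $\varepsilon^2A^2$ and at distance at least $A^2/R$ from $t_0$ and $t_1$. Assume that $\bar X\in Q$ and $\bar X^1\ge2\eta$ on each $I_j$. If $k=2$, assume also that for $s\in I_1$ and $t\in I_2$,*
$$t-s\ge\varepsilon^2A^2,\qquad\bar X^1_s,\ \bar X^1_t,\ |\bar X_t-\bar X_s|\le R\sqrt{t-s}.$$
*Then for a trap at any point of $\mathcal B$ at time $t_0$, the following event has probability at least $\varepsilon^{21}$: the trap stays in $\{y^1>\eta\}$ during $[t_0,t_1]$, has a contact in each $I_j$, and is in $\mathcal B$ at time $t_1$.*

*Proof.* By thinning the clock we may assume $\gamma\le1$. Let $N_j$ count the rings in $I_j$ at which $Y=\bar X$. Let $\mathcal S$ be the event that $Y^1>\eta$ on $[t_0,t_1]$ and $Y_{t_1}\in\mathcal B$.

Apply (A.2) in the half-space $\{y^1>\eta\}$. Each of the $k+1$ legs between $t_0$, the rings and $t_1$ has kernel at least $c\varepsilon^2A^{-d}$. Summing over the endpoint in $\mathcal B$,
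$$\mathbb E\Big[\mathbf 1_{\mathcal S}\prod_jN_j\Big]\ge c\,\varepsilon^{2k+2}\prod_j|I_j|A^{-d}.$$

Put $g=1+\int_0^{RA^2}p_r(0)\,dr\le C\Lambda A^{2-d}$. Each $I_j$ is preceded by a gap of length at least $\varepsilon^2A^2$, so the Markov property gives
$$\mathbb E\Big[\prod_jN_j^2\Big]\le C\prod_j|I_j|\,(\varepsilon A)^{-d}g.$$
The second moment method bounds the probability from below by $c\,\varepsilon^{20}\Lambda^{-2}\ge\varepsilon^{21}$. ∎

Define $\beta=A^d\phi^2\varepsilon^{43}$. By (6.1), we can choose $C_1$ so that $\beta\ge\Lambda^{20}$ whenever $A\ge A_0$.

### 6.2 Every window is flat

**Lemma 6.3.** $\ \widehat{\mathbb P}[\mathcal O,\ \max_j\operatorname{osc}(W_j)>\delta]\le T^{-2}$.

*Proof.* For a window $W$, let $W^+=[t_0,t_1]$ be $W$ extended by $\ell$ on both sides. Given a mirror, let $S$ be the set of excursions in which $\bar X^1>\eta$ at some time of $W^+\cap[0,T]$.

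On $\mathcal R$, travelling from the mirror to height $\eta$ takes time at least $\eta^2\Lambda^{-4}$. Hence $|S|\le7\Lambda^{14}$. By (2.3), summed over sign patterns,
$$\widehat{\mathbb P}\big[|S|\le7\Lambda^{14},\ \mathcal G_S(\sigma|_S)\ge\beta\big]\le2^{7\Lambda^{14}}e^{-\beta}.$$
There are at most $T^2$ choices of mirror and window. So it suffices to show that, on $\mathcal O\cap\{\operatorname{osc}(W)>\delta\}$, some mirror has $\mathcal G_S(\sigma|_S)\ge\beta$.

Choose $s<t$ in $W$ with $|X_t-X_s|>\delta$. By $\mathcal R$, $t-s\ge A^2\Lambda^{-8}$. If $|X_t-X_s|>K\sqrt{t-s}$, enlarge $[s,t]$ inside $W$, in steps of length at most one, until this inequality first fails. It must fail eventually, since $A\le K\sqrt\ell$. Each step changes $|X_t-X_s|$ by at most $\Lambda^2$. In either case we obtain $s<t$ with
$$t-s\ge A^2\Lambda^{-8},\qquad\tfrac12A\Lambda^{-4}\le|X_t-X_s|\le K\sqrt{t-s}.$$

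Take a coordinate in which $|X_t-X_s|$ is attained, and place the mirror at an integer level nearest to the midpoint. Let $I_1=[s,s+\varepsilon^2A^2]$ and $I_2=[t-\varepsilon^2A^2,t]$. By $\mathcal R$, both have oscillation at most $\eta$. They lie on opposite sides of the mirror and satisfy the hypotheses of Lemma 6.2 in $W^+$.

Consider traps that are in $\mathcal B$ at time $t_0$, behave as in Lemma 6.2 during $W^+$, and avoid $Q$ at all other times of $[0,T]$. Their contacts lie in $S$ and in a single excursion of the trap. They have an interval from $I_1$ to $I_2$, so $\sigma\not\sim\zeta$. Their $\Pi$-mass is at least $\frac12\nu|\mathcal B|\phi^2\varepsilon^{21}\ge\beta$. ∎

### 6.3 Connecting the windows

Fix a mirror. Call a window *far* if $\bar X^1\ge\delta$ throughout it. Let $k_0$ be the number of windows that are not far, and let $k_\pm$ be the numbers of far windows with sign $\pm$.

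**Lemma 6.4.** *If $\bar X$ stays in $Q$, then*
$$\widehat{\mathbb P}\big[\min(k_+,k_-)>8k_0\mid\bar X\big]\le Te^{-\beta/(9\Lambda^2)}.$$

*Proof.* Let $W_i,W_j$ be far, with $i<j$. Consider traps with the following behaviour.

- In each of the two windows they behave as in Lemma 6.2, with $I_1$ the middle third of the window.
- Between the two windows they stay in $\{y^1>3A\}$ and travel from $\mathcal B$ to $\mathcal B$.
- Before $W_i$ and after $W_j$ they avoid $Q$.

By (A.2), the middle leg has probability at least $c(j-i)^{-1-d/2}\ge c(j-i)^{-2}$. Such traps have contacts in exactly these two windows, and an interval from one to the other. Their $\Pi$-mass is at least
$$c\,A^d\phi^2\varepsilon^{42}(j-i)^{-2}\ge\beta(j-i)^{-2}.\tag{6.2}$$
Different pairs $(i,j)$ give disjoint sets of $\zeta$.

Split $\{1,\dots,n\}$ into two consecutive parts whose sizes differ by at most one, and repeat until only singletons remain. This gives a binary tree with at most $2\Lambda$ generations. We attach to each node $E$ a set $\mathcal C(E)\subset E$ of far windows, determined by $\bar X$.

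- For a singleton, $\mathcal C(E)=E$ if its window is far, and $\mathcal C(E)=\emptyset$ otherwise.
- Suppose both children $E',E''$ satisfy $|\mathcal C(E')|\ge|E'|/\Lambda$ and $|\mathcal C(E'')|\ge|E''|/\Lambda$. Then put $\mathcal C(E)=\mathcal C(E')\cup\mathcal C(E'')$ and call $E$ a *merging node*.
- Otherwise one child, say $E'$, violates its inequality. Put $\mathcal C(E)=\mathcal C(E'')$.

Write $\Delta(E)=|E|-|\mathcal C(E)|$. In the last case the discarded set satisfies $|\mathcal C(E')|\le\Delta(E')/(\Lambda-1)$. So at every node with children,
$$\Delta(E)\le\Big(1+\frac1{\Lambda-1}\Big)\big(\Delta(E')+\Delta(E'')\big).$$
At the root this gives $\Delta\le(1+\frac1{\Lambda-1})^{2\Lambda}k_0\le8k_0$.

At a merging node, consider the event that $\sigma$ takes one value on $\mathcal C(E')$ and the opposite value on $\mathcal C(E'')$. By (2.3) and (6.2), its conditional probability is at most
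$$\exp\big(-\beta\,|\mathcal C(E')|\,|\mathcal C(E'')|/|E|^2\big)\le e^{-\beta/(9\Lambda^2)}.$$
There are fewer than $T$ merging nodes. If none of these events occurs, induction up the tree shows that $\sigma$ is constant on the set attached to the root. Then $\min(k_+,k_-)\le8k_0$. ∎

*Proof of Proposition 6.1.* By Lemmas 6.3 and 6.4, outside an event of probability at most $1/T$, the following holds on $\mathcal O$. All windows have oscillation at most $\delta$, and $\min(k_+,k_-)\le8k_0$ for every mirror under consideration.

Fix a coordinate, and let $y_j$ be its value at the left endpoint of $W_j$. Let $\mu$ be an integer median of the $y_j$, and put $H(a)=\#\{j:y_j\ge a\}$. For the mirror at level $m$, a window with $|y_j-m|\ge2\delta$ is far. So if $\mu+2\delta\le m\le A$, then
$$k_-\ge n/2\ge H(m+2\delta),\qquad k_+\ge H(m+2\delta),\qquad k_0\le H(m-2\delta)-H(m+2\delta).$$
It follows that $H(m+2\delta)\le\frac89H(m-2\delta)$. This inequality is trivial for $m>A$.

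Thus $H(\mu+4i\delta)\le(8/9)^in$ for all $i\geq0$. Since $n\le T$, we get $y_j\le\mu+40\delta\Lambda$ for all $j$. The same argument applies below the median and in each coordinate. Therefore
$$\operatorname{osc}([0,T])\le100\,\delta\Lambda\le A/2.\qquad∎$$

## Appendix A. Random walk estimates

The kernel of a trap is $p_t(x)=\prod_ih_t(x^i)$. Here $h_t(k)=e^{-2\rho t}I_k(2\rho t)$, with $I_k$ the modified Bessel function, and $h_t(k)$ decreases in $|k|$. We use the following standard local limit bounds, see [12, Chapter 2]:
$$\|p_t\|_{\ell^\infty}\le C(1+t)^{-d/2},\quad\|\nabla p_t\|_{\ell^1}\le C(1+t)^{-1/2},\quad\|\nabla p_t\|_{\ell^\infty}\le C(1+t)^{-(d+1)/2}.\tag{A.0}$$
For $t\ge1$ we also use $k^2h_t(k)\le C\sqrt t$ for all $k$, and $h_t(k)\ge c_Rt^{-1/2}$ for $|k|\le R\sqrt t$.

**Lemma A.1.** *Let $p^+$ be the kernel of a trap killed on $\{x^1=0\}$. For $t\ge1$ and $u^1,v^1\ge1$,*
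$$p_t^+(u,v)\le Cu^1v^1t^{-1-d/2},\qquad\frac{v^1}{u^1}\,p_t^+(u,v)\le Ct^{-d/2}.\tag{A.1}$$
*If moreover $u^1,v^1,|u-v|\le R\sqrt t$, then*
$$p_t^+(u,v)\ge c_R\,u^1v^1t^{-1-d/2}.\tag{A.2}$$

*Proof.* The kernel factorizes, so it is enough to treat $d=1$. There $p_t^+(u,v)=h_t(u-v)-h_t(u+v)$. The Bessel recurrence gives
$$h_t(k-1)-h_t(k+1)=\frac k{\rho t}\,h_t(k).$$
Sum this over $k=|u-v|+1,\ |u-v|+3,\dots,u+v-1$. These integers add up to $uv$, so
$$\frac{uv}{\rho t}\,h_t(u+v)\le p_t^+(u,v)\le\frac{uv}{\rho t}\,h_t(u-v).$$
This proves (A.2) and the first bound in (A.1). For the second bound, if $v\le2u$, use $p_t^+(u,v)\le h_t(u-v)$. If $v>2u$, then
$$\frac vu\,p_t^+(u,v)\le\frac{4(v-u)^2}{\rho t}\,h_t(v-u)\le Ct^{-1/2}.\qquad∎$$
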